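\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{\bf A remainder of optimal order for the fundamental gap via the coupling by reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\d{\textup{d}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a convex potential on a convex domain $\Omega\subset\R^n$ of diameter $D$. Andrews and Clutterbuck proved that the Dirichlet spectral gap of $-\Delta+V$ is at least $3\pi^2/D^2$. We show that it is at least $3\pi^2/D^2+c\,\sigma^2/D^4$, where $c>0$ is a universal constant and $\sigma^2$ is the least mean square distance of the ground state measure from a line. The remainder has the optimal order in every dimension. For $V=0$ it is bounded below by a multiple of $w^2/(nD^4)$, where $w$ is the width of $\Omega$. This improves the remainder $c_nw^6/D^8$ of Amato, Bucur and Fragal\`a and settles their question about the optimal power of the width. We obtain the same improvement of the spectral gap comparison theorem for an arbitrary modulus of convexity. The proof rests on a new Lyapunov function for the coupling by reflection.
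\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded open convex set of diameter $D$, and let $L=-\Delta+V$ be a Schr\"odinger operator on $\Omega$ with Dirichlet boundary condition. We write $\lambda_0<\lambda_1$ for its first two eigenvalues and $\phi_0>0$, $\phi_1$ for corresponding eigenfunctions of unit norm in $L^2(\Omega)$. The probability measure $\d\mu=\phi_0^2\,\d x$ is called the ground state measure.

The fundamental gap conjecture \cite{van,Yau,Ashbaugh} asserts that
\begin{equation}\label{gap}
\lambda_1-\lambda_0\geq\frac{3\pi^2}{D^2}
\end{equation}
whenever $V$ is convex. Andrews and Clutterbuck \cite{AC} deduced it from a comparison theorem. An even function $\tilde V\in C^1([-D/2,D/2])$ is a {\it modulus of convexity} of $V$ if
\begin{equation}\label{convex}
\Big\<\nabla V(x)-\nabla V(y),\frac{x-y}{|x-y|}\Big\>\geq2\tilde V'\Big(\frac{|x-y|}2\Big),\qquad x\neq y.
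\end{equation}
Let $\tilde\lambda_i$ and $\tilde\phi_i$ be the Dirichlet eigenvalues and eigenfunctions of $-\frac{\d^2}{\d r^2}+\tilde V$ on $[-D/2,D/2]$. For smooth strictly convex $\Omega$ and smooth $V$ satisfying \eqref{convex}, Theorems 1.5 and 1.3 of \cite{AC} state that
\begin{equation}\label{logconcave}
\Big\<\nabla\log\phi_0(x)-\nabla\log\phi_0(y),\frac{x-y}{|x-y|}\Big\>\leq2(\log\tilde\phi_0)'\Big(\frac{|x-y|}2\Big),\qquad x\ne y,
\end{equation}
and
\begin{equation}\label{comparison}
\lambda_1-\lambda_0\geq\tilde\lambda_1-\tilde\lambda_0.
\end{equation}
Gong, Li and Luo \cite{GLL} gave probabilistic proofs of both statements.

The constant in \eqref{gap} is approached by boxes which collapse to a segment, so one may ask how much is gained away from this limit. To our knowledge, the strongest answer so far is due to Amato, Bucur and Fragal\`a \cite[Theorem 1]{ABF}: if $V=0$ and $\Omega$ has width $w$, then
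\begin{equation}\label{ABF}
\lambda_1-\lambda_0\geq\frac{3\pi^2}{D^2}+c_n\frac{w^6}{D^8}.
\end{equation}
They left open whether the power $6$ is optimal. They also observed that \eqref{ABF} cannot hold uniformly over convex potentials, since a potential can confine the ground state to a thin part of $\Omega$. For the first nonzero Neumann eigenvalue, quadratic remainders are known; see \cite[Theorem 2]{ABF} and \cite{WangXu}. In a study of the $p$-Laplacian as $p\downarrow2$, Chen and Hauer \cite{ChenHauer} recently proved a related qualitative statement: the ground state measures of gap-minimizing domains concentrate on a segment.

The purpose of this paper is to find the correct order of the remainder, with a potential and for every modulus of convexity. The relevant quantity is
\begin{equation}\label{sigma}
\sigma^2=\min_{\ell}\int_\Omega\dist(x,\ell)^2\,\d\mu(x),
\end{equation}
where $\ell$ runs over all straight lines in $\R^n$. Equivalently, $\sigma^2$ is the sum of the $n-1$ smallest eigenvalues of the covariance matrix of $\mu$. We shall prove in Theorem \ref{main} that \eqref{convex} implies
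\begin{equation}\label{result}
\lambda_1-\lambda_0\geq\tilde\lambda_1-\tilde\lambda_0+c\,\frac{\sigma^2}{D^4},
\end{equation}
where $c>0$ depends only on the one-dimensional model, and not on $n$, $\Omega$ or $V$. For convex $V$ this gives, with a universal constant $c>0$,
\begin{equation}\label{result2}
\lambda_1-\lambda_0\geq\frac{3\pi^2}{D^2}+c\,\frac{(n-1)^2}{D^4(\lambda_0-\inf V)},
\end{equation}
and for $V=0$ it gives
\begin{equation}\label{result3}
\lambda_1-\lambda_0\geq\frac{3\pi^2}{D^2}+\frac cn\,\frac{w^2}{D^4}.
\end{equation}
Thus the power $6$ in \eqref{ABF} can be lowered to $2$. Boxes show that it cannot be lowered further.

Our tool is the coupling by reflection of Lindvall and Rogers \cite{Lindvall}. Its use for eigenvalue estimates goes back to Chen and Wang \cite{ChenWang}, and we work in the framework of \cite{GLL}; see \cite{CWY} for the sphere. That framework follows the distance between two coupled particles. We also follow the integral, along the segment joining them, of the defect in \eqref{logconcave}. This integral is a relative of Korevaar's concavity function \cite{Korevaar}, and the differential inequality which it satisfies (Lemma \ref{key}) is the main new ingredient. We combine it with the distance in a multiplicative way, as is done with Lyapunov functions in \cite{EGZ}. It follows that, when \eqref{comparison} is nearly an equality, the particles have a good chance of separating to distance almost $D$ without turning the segment between them. This forces $\mu$ to lie near a line.

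The paper has three parts. Section 2 contains the proof of \eqref{result}. In Section 3 we specialize to convex potentials, derive \eqref{result2} and \eqref{result3}, and discuss optimality. The appendix contains three auxiliary results.

\section{The quantitative spectral gap comparison theorem}

We attach to the coupled process an expected total cost $G$. In Subsection \ref{upper} we bound $G$ from above, at suitable starting points, by the excess in \eqref{comparison}. In Subsection \ref{lower} we bound it from below, at all starting points, in terms of $\sigma^2$. The two bounds are combined in Subsection \ref{conclusion}.

\subsection{A Lyapunov function for the coupling by reflection}\label{upper}

We begin with the notation. Until Subsection \ref{conclusion}, we take $D=2$ and assume that $\Omega$ is smooth and strictly convex with $\diam\Omega\leq2$, and that $V\in C^\infty(\bar\Omega)$ satisfies \eqref{convex}. The letters $c,C$, with or without indices, denote positive constants which {\it depend only on $\tilde V$}. We write $f\asymp g$ if $cg\leq f\leq Cg$.

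The function $\tilde\phi_0$ is even and $\tilde\phi_1$ is odd. Normalize them by $\tilde\phi_0(0)=\tilde\phi_1'(0)=1$, and put, for $0\leq r<1$,
$$\gamma=\tilde\lambda_1-\tilde\lambda_0,\quad \psi=\frac{\tilde\phi_0'}{\tilde\phi_0},\quad\Psi=\frac{\tilde\phi_1}{\tilde\phi_0},\quad M(r)=\int_0^r\tilde\phi_0^2,\quad S(r)=\int_0^r\tilde\phi_0^{-2}.$$
The eigenvalue equations give
\begin{equation}\label{odes}
\psi'+\psi^2=\tilde V-\tilde\lambda_0,\qquad\Psi''+2\psi\Psi'=-\gamma\Psi,\qquad S''+2\psi S'=0,
\end{equation}
and $\Psi'(r)=\gamma\,\tilde\phi_0(r)^{-2}\int_r^1\tilde\phi_0\tilde\phi_1$. Both eigenfunctions are positive on $(0,1)$ and have a simple zero at $1$. Moreover, $\psi(0)=0$ and $\psi'$ is bounded above. Hence
\begin{equation}\label{sizes}
\tilde\phi_0\asymp\Psi'\asymp1-r,\qquad\Psi\asymp M\asymp r,\qquad S\asymp\frac r{1-r},\qquad\psi\leq C_0r.
\end{equation}

The estimate \eqref{logconcave}, with $D=2$, remains true when $\diam\Omega=2l<2$. Indeed, let $\hat\phi_0$ be the ground state of $-\frac{\d^2}{\d r^2}+\tilde V$ on $[-l,l]$. Its eigenvalue exceeds $\tilde\lambda_0$, so $\tilde\phi_0\hat\phi_0'-\tilde\phi_0'\hat\phi_0$ decreases from $0$ on $[0,l)$. Thus $(\log\hat\phi_0)'\leq\psi$ there.

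Set $u=\log\phi_0$, so that
\begin{equation}\label{equ}
\Delta u+|\nabla u|^2=V-\lambda_0.
\end{equation}
On $\O=\{z=(x,y)\in\Omega\times\Omega:x\neq y\}$ we use the coordinates
$$m=\frac{x+y}2,\qquad\beta=\frac{x-y}{|x-y|},\qquad\xi=\frac{|x-y|}2\in(0,1),$$
and the functions
$$b=\nabla u(x)+\nabla u(y),\quad\alpha=\nabla u(x)-\nabla u(y),\quad F=\<\alpha,\beta\>,\quad\alpha^\perp=\alpha-F\beta.$$
In this notation \eqref{logconcave} reads
\begin{equation}\label{Q}
Q:=2\psi(\xi)-F\geq0\quad\mbox{on }\O.
\end{equation}
Together with \eqref{sizes}, it implies
\begin{equation}\label{semi}
\<\nabla u(x)-\nabla u(y),x-y\>\leq C_0|x-y|^2.
\end{equation}

Let $B_t$ be a Brownian motion in $\R^n$ with filtration $(\F_t)$. The coupling by reflection is the process $z_t=(X_t,Y_t)$ given by
\begin{equation}\label{SDE}
\begin{split}
\d X_t&=\sqrt2\,\d B_t+2\nabla u(X_t)\,\d t,\\
\d Y_t&=\sqrt2\,(I-2\beta_t\beta_t^\ast)\,\d B_t+2\nabla u(Y_t)\,\d t
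\end{split}
\end{equation}
up to the coupling time $\tau=\inf\{t:X_t=Y_t\}$, after which $Y_t=X_t$. A subscript $t$ indicates evaluation at $z_t$. Each of $X$ and $Y$ is a $\mu$-reversible diffusion with generator $A=\Delta+2\nabla u\cdot\nabla$, and neither reaches $\partial\Omega$; see \cite[Subsection 2.1 and Lemma A.1]{GLL}. As in \cite{GLL}, It\^o's formula gives, for $t<\tau$,
\begin{equation}\label{motion}
\d\xi_t=\sqrt2\,\<\beta_t,\d B_t\>+F_t\,\d t,\qquad\d\beta_t=\frac{\alpha_t^\perp}{\xi_t}\,\d t,
\end{equation}
while $\d m_t=\sqrt2\,(I-\beta_t\beta_t^\ast)\,\d B_t+b_t\,\d t$. The martingale parts of $\xi$ and $m$ are orthogonal. The generator of $z_t$ on $\O$ is therefore
\begin{equation}\label{generator}
\L=\partial_\xi^2+(2\psi(\xi)-Q)\,\partial_\xi+\M,\qquad\M=\Delta_m^\perp+\<b,\nabla_m\>+\frac1\xi\<\alpha^\perp,\nabla_\beta\>,
\end{equation}
where $\Delta_m^\perp$ is the Laplacian in the directions of $m$ orthogonal to $\beta$.

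If $Z\in C^2(\O)$ and $g_1,g_2\in C(\O)$ are nonnegative, then
\begin{equation}\label{dynkin}
\L Z\leq g_2-g_1\quad\Longrightarrow\quad\E\int_0^\tau g_1(z_t)\,\d t\leq Z(z_0)+\E\int_0^\tau g_2(z_t)\,\d t.
\end{equation}
To see this, apply It\^o's formula up to the exit times from compact subsets of $\O$ and use monotone convergence.

\begin{lemma}\label{occupation}
For every starting point,
\begin{equation}\label{occ1}
\E\int_0^\tau\frac{\d t}{1-\xi_t}\leq C\xi_0;
\end{equation}
in particular, $\E\tau<\infty$. If $\xi_0=1/2$ and $0<s<1$, then
\begin{equation}\label{occ2}
\E\int_0^\tau\frac{\d t}{(1-\xi_t)^2}\leq C,\qquad\E\int_0^\tau\frac{\d t}{\max\{1-\xi_t,s\}^4}\leq\frac Cs.
\end{equation}
\end{lemma}

\begin{proof}
Let $g(\xi)$ be any of the three integrands, and define $h$ by $h(0)=0$ and $h'(r)=\tilde\phi_0(r)^{-2}\int_r^1g\tilde\phi_0^2$. Then $\L h(\xi)=-g-Qh'\leq-g$, so the expectation in question is at most $h(\xi_0)$. By \eqref{sizes}, $h'\leq C$ on $[0,1)$ in the first case. On $[0,1/2]$ we have $h'\leq C$ in the second case and $h'\leq C/s$ in the third.
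\end{proof}

We now introduce the function on which the proof is based. For $z\in\O$ and $0\leq r\leq\xi$, the points $x_r=m+r\beta$ and $y_r=m-r\beta$ belong to $\Omega$. Put
$$U(r)=2\log\tilde\phi_0(r)-u(x_r)-u(y_r),\qquad q(r)=U'(r).$$
These functions of $r$ depend on $m$ and $\beta$, but not on $\xi$. We have $q(0)=0$ and $q(r)=Q(x_r,y_r)\geq0$ for $r>0$; in particular $q(\xi)=Q$. The inequality $U(\xi)\geq U(0)$ means that
\begin{equation}\label{threepoint}
\phi_0(x)\phi_0(y)\leq\tilde\phi_0(\xi)^2\phi_0(m)^2.
\end{equation}
Define the nonnegative function $K\in C^2(\O)$ by
\begin{equation}\label{K}
K=\int_0^\xi M(r)q(r)\,\d r=\int_0^\xi\big[U(\xi)-U(r)\big]\tilde\phi_0(r)^2\,\d r.
\end{equation}

\begin{lemma}\label{key}
On $\O$ we have
\begin{align*}
\L K\leq{}&2\tilde\phi_0(\xi)^2Q-\frac12M(\xi)Q^2-\frac12\int_0^\xi q^2\tilde\phi_0^2\,\d r\\
&-\frac12|\alpha^\perp|^2\int_0^\xi\Big(1-\frac{r^2}{\xi^2}\Big)\tilde\phi_0^2\,\d r.
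\end{align*}
\end{lemma}

\begin{proof}
Fix $z\in\O$. Throughout the proof the coefficients of $\M$ are evaluated at $z$. Write
$$f(r)=\<\nabla u(x_r)-\nabla u(y_r),\beta\>=2\psi(r)-q(r),\qquad p_\pm=\frac12\Big(b\pm\frac r\xi\alpha^\perp\Big).$$
By \eqref{generator} and \eqref{equ}, with $u_{\beta\beta}=\<(\nabla^2u)\beta,\beta\>$,
\begin{align*}
\M[u(x_r)]&=\Delta u(x_r)-u_{\beta\beta}(x_r)+2\<p_+,\nabla u(x_r)\>\\
&=V(x_r)-\lambda_0-u_{\beta\beta}(x_r)-|\nabla u(x_r)-p_+|^2+|p_+|^2.
\end{align*}
The same formula holds with $y_r$ and $p_-$. Since $f'(r)=u_{\beta\beta}(x_r)+u_{\beta\beta}(y_r)$, adding the two formulas gives
\begin{equation}\label{MU}
\M[U(r)]=2\lambda_0-V(x_r)-V(y_r)+f'(r)+E(r)-\frac{|b|^2}2-\frac{r^2}{2\xi^2}|\alpha^\perp|^2,
\end{equation}
where $E(r)=|\nabla u(x_r)-p_+|^2+|\nabla u(y_r)-p_-|^2$. As $p_+-p_-$ is orthogonal to $\beta$, the $\beta$-components of the two vectors in $E(r)$ differ by $f(r)$. Hence $E(r)\geq f(r)^2/2$. At $r=\xi$ these vectors are $\pm F\beta/2$, so $E(\xi)=f(\xi)^2/2$. Next, integration of \eqref{convex} yields
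$$V(x)+V(y)-V(x_r)-V(y_r)\geq2\tilde V(\xi)-2\tilde V(r).$$
It now follows from \eqref{MU} that
\begin{equation}\label{MUU}
\M[U(\xi)-U(r)]\leq J(\xi)-J(r)-\frac12\Big(1-\frac{r^2}{\xi^2}\Big)|\alpha^\perp|^2,
\end{equation}
where, by the first equation in \eqref{odes},
$$J:=f'+\tfrac12f^2-2\tilde V+2\tilde\lambda_0=-q'-2\psi q+\tfrac12q^2.$$
The weight in \eqref{K} is chosen so that the linear part of $J$ integrates exactly. Indeed, $\tilde\phi_0^2J=-(\tilde\phi_0^2q)'+\frac12\tilde\phi_0^2q^2$. Multiplying \eqref{MUU} by $\tilde\phi_0(r)^2$ and integrating over $[0,\xi]$, we obtain
\begin{align*}
\M K\leq{}&M(\xi)\Big[-q'(\xi)-2\psi(\xi)Q+\frac12Q^2\Big]+\tilde\phi_0(\xi)^2Q\\
&-\frac12\int_0^\xi q^2\tilde\phi_0^2\,\d r-\frac12|\alpha^\perp|^2\int_0^\xi\Big(1-\frac{r^2}{\xi^2}\Big)\tilde\phi_0^2\,\d r.
\end{align*}
On the other hand, $\partial_\xi K=M(\xi)Q$, so that
$$\partial_\xi^2K+(2\psi(\xi)-Q)\partial_\xi K=\tilde\phi_0(\xi)^2Q+M(\xi)\big[q'(\xi)+2\psi(\xi)Q-Q^2\big].$$
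The sum of the last two displays is the assertion.
\end{proof}

Define the running cost and the expected total cost by
\begin{equation}\label{W}
W=(1-\xi)Q+\xi^2\big(Q^2+|\alpha^\perp|^2\big)+\xi\int_0^\xi q^2\tilde\phi_0^2\,\d r,\qquad G(z)=\E_z\int_0^\tau W_t\,\d t.
\end{equation}

\begin{lemma}\label{lyapunov}
There are $\kappa,c_1>0$, depending only on $\tilde V$, such that the function $\Phi=\Psi(\xi)(1+\kappa K)$ satisfies
$$\L\Phi\leq-\gamma\Phi-c_1W\qquad\mbox{and}\qquad c\,\xi\leq\Phi\leq CW+\frac C{1-\xi}.$$
\end{lemma}

\begin{proof}
By \eqref{odes}, $\L\Psi(\xi)=-\gamma\Psi-Q\Psi'$. Hence
$$\L\Phi=-\gamma\Phi-(1+\kappa K)Q\Psi'+2\kappa\Psi'MQ+\kappa\Psi\L K.$$
In view of \eqref{sizes}, we can choose $\kappa$ so small that $2\kappa(\Psi'M+\Psi\tilde\phi_0^2)\leq\Psi'/2$ on $[0,1)$. Lemma \ref{key} then gives
$$\L\Phi\leq-\gamma\Phi-\frac12Q\Psi'-\frac\kappa2\Psi\Big[MQ^2+\int_0^\xi q^2\tilde\phi_0^2\,\d r+\frac34M(\xi/2)|\alpha^\perp|^2\Big],$$
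and the first assertion follows from \eqref{sizes}. For the second, note that $\Phi\asymp\xi(1+K)$ and
$$K\leq\int_0^\xi\Big(q^2\tilde\phi_0^2+\frac{M^2}{4\tilde\phi_0^2}\Big)\d r\leq\int_0^\xi q^2\tilde\phi_0^2\,\d r+\frac C{1-\xi}.$$
This completes the proof.
\end{proof}

We can now relate $G$ to the excess $\eps:=\lambda_1-\lambda_0-\gamma$.

\begin{proposition}\label{prop-upper}
There is $\eps_0>0$, depending only on $\tilde V$, such that $\eps\leq\eps_0$ implies
$$\inf_{z\in\O}\frac{G(z)}{\xi(z)}\leq C\max\{\eps,0\}.$$
\end{proposition}

\begin{proof}
The function $v=\phi_1/\phi_0$ is nonconstant and satisfies $Av=-(\lambda_1-\lambda_0)v$. It is smooth on $\bar\Omega$ (see \cite{SWYY}), hence Lipschitz. Put $H(x,y)=v(x)-v(y)$. Since $\Phi\geq c\,\xi$, the supremum of $H/\Phi$ over $\O$ is finite and positive. We multiply $v$ by a positive constant to make it equal to $1$.

Then $Z=\Phi-H\geq0$. Write $\eps_+=\max\{\eps,0\}$. If $\eps_0$ is small enough, Lemma \ref{lyapunov} yields
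$$\L Z\leq-\gamma\Phi-c_1W+(\lambda_1-\lambda_0)H\leq\eps\Phi-c_1W\leq\frac{C\eps_+}{1-\xi}-\frac{c_1}2W.$$
By \eqref{dynkin} and \eqref{occ1}, $G\leq C(Z+\eps_+\xi)$ on $\O$. Choose $z^k\in\O$ with $\Phi(z^k)\leq(1+1/k)H(z^k)$. Then
$$\frac{Z(z^k)}{\xi(z^k)}\leq\frac{H(z^k)}{k\,\xi(z^k)}\leq\frac{2\,{\rm Lip}(v)}k\longrightarrow0,$$
which proves the claim.
\end{proof}

\subsection{Lower bound for the expected cost}\label{lower}

In the next two lemmas we fix $z_0\in\O$ with $\xi_0=1/2$ and a number $\delta>0$ with $G(z_0)\leq\delta$. Let $\tau_r=\inf\{t:\xi_t=r\}$. For $0<s\leq1/8$, put
$$T=\tau_{1-s},\qquad\zeta=\tau_{1/4},\qquad\A=\{T<\zeta\}.$$
In the one-dimensional model, where $Q=0$, the event $\A$ has probability of order $s$. We show that the same is true here as soon as $s$ is large compared with $\delta$, even if the direction $\beta_t$ is required to end close to where it started.

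\begin{lemma}\label{hit}
There are positive constants $\Lambda$ and $t_0<t_1$, depending only on $\tilde V$, such that for $\Lambda\delta\leq s\leq1/8$,
$$\P\big(\A,\ t_0\leq T\leq t_1,\ |\beta_T-\beta_0|\leq\sqrt s\,\big)\geq c\,s.$$
\end{lemma}

\begin{proof}
We have $\zeta<\tau<\infty$ almost surely, and $\xi_t\geq1/4$ for $t\leq\zeta$. Thus \eqref{W} gives
\begin{equation}\label{cost}
\E\int_0^\zeta\big(Q_t^2+|\alpha_t^\perp|^2\big)\,\d t\leq16\,\delta.
\end{equation}
Since $\L S(\xi)=-QS'(\xi)$, optional stopping at $T\wedge\zeta$ yields
$$\big[S(1-s)-S(1/4)\big]\P(\A)=S(1/2)-S(1/4)-\E\int_0^{T\wedge\zeta}Q_tS'(\xi_t)\,\d t.$$
For $t\leq T$ we have $S'(\xi_t)\leq C\max\{1-\xi_t,s\}^{-2}$. By the Cauchy--Schwarz inequality, \eqref{cost} and \eqref{occ2}, the last expectation is at most $C\sqrt{\delta/s}\leq C\Lambda^{-1/2}$. As $S(1-s)\leq C/s$, there is $c_2>0$ such that, for all sufficiently large $\Lambda$,
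\begin{equation}\label{PA}
\P(\A)\geq4c_2s.
\end{equation}

We shall remove three exceptional events from $\A$. The process $S(\xi_{t\wedge T\wedge\zeta})$ is a bounded nonnegative supermartingale. Hence, for any stopping time $\rho$,
\begin{equation}\label{conditional}
\P(\A\,|\,\F_\rho)\leq\frac{S(\xi_\rho)}{S(1-s)}\leq\frac{Cs}{1-\xi_\rho}\qquad\mbox{on }\{\rho<T\wedge\zeta\}.
\end{equation}
By Fubini's theorem, every nonnegative progressively measurable process $g_t$ therefore satisfies
\begin{equation}\label{weighted}
\E\Big[{\bf1}_\A\int_0^Tg_t\,\d t\Big]\leq Cs\,\E\int_0^{T\wedge\zeta}\frac{g_t}{1-\xi_t}\,\d t.
\end{equation}

First take $g_t=|\alpha_t^\perp|$. On $\A$ we have $|\beta_T-\beta_0|\leq4\int_0^T|\alpha^\perp_t|\,\d t$ by \eqref{motion}. The Cauchy--Schwarz inequality, \eqref{cost} and \eqref{occ2} give $\E[{\bf1}_\A|\beta_T-\beta_0|]\leq Cs\sqrt\delta$. Consequently,
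$$\P\big(\A,\ |\beta_T-\beta_0|>\sqrt s\,\big)\leq Cs\,\Lambda^{-1/2}.$$

Next take $g_t=1$. By \eqref{occ1}, $\E[{\bf1}_\A T]\leq Cs$, and so
$$\P(\A,\ T>t_1)\leq Cs/t_1.$$

Finally, the drift of $\xi_t$ is at most $2C_0$. If $2C_0t_0\leq1/8$ and $\tau_{3/4}<t_0$, then the martingale part of $\xi_t$ reaches $1/8$ before time $t_0$. By Doob's inequality this has probability at most $128\,t_0$. Since $\tau_{3/4}<T$ on $\A$, we deduce from \eqref{conditional} with $\rho=\tau_{3/4}$ that
$$\P(\A,\ T<t_0)\leq Cs\,t_0.$$

Choose $\Lambda$ and $t_1$ large and $t_0$ small, so that each of the three bounds is at most $c_2s$. The lemma follows from \eqref{PA}.
\end{proof}

Choose orthonormal coordinates $x=(x^1,x')\in\R\times\R^{n-1}$ whose first axis has the direction $\beta_0$. Since $\diam\Omega\leq2$, we may place the origin so that $\Omega\subset\{|x^1|\leq1\}$. Consider the two caps
$$\Omega_s^\pm=\{x\in\Omega:\pm x^1>1-4s\}.$$

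\begin{lemma}\label{caps}
If $\Lambda\delta\leq s\leq1/8$, then $\mu(\Omega_s^+)\geq c\,s^3$ and $\mu(\Omega_s^-)\geq c\,s^3$.
\end{lemma}

\begin{proof}
On the event in Lemma \ref{hit},
$$X_T^1-Y_T^1=2(1-s)\<\beta_T,\beta_0\>\geq2(1-s)(1-s/2)\geq2-3s.$$
Hence $X_T^1\geq1-3s$ and $Y_T^1\leq-(1-3s)$. Let $g$ be a smooth function of $x^1$ with $0\leq g\leq1$ and $|\nabla g|\leq2/s$, equal to $0$ for $x^1\leq1-4s$ and to $1$ for $x^1\geq1-3s$. Lemmas \ref{hit} and \ref{capacity} give
$$c\,s\leq\P\Big(\sup_{t_0\leq t\leq t_1}g(X_t)\geq1\Big)\leq C\int_\Omega(g^2+|\nabla g|^2)\,\d\mu\leq Cs^{-2}\mu(\Omega_s^+).$$
The process $Y$ has the same generator as $X$, so the same argument applies to $\Omega_s^-$.
\end{proof}

The diameter bound makes the two caps narrow. The next proof transfers their mass to the middle of $\Omega$.

\begin{proposition}\label{prop-lower}
For every $z\in\O$, we have $G(z)\geq c\,\sigma^2\xi(z)$.
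\end{proposition}

\begin{proof}
We may assume $G(z)<\infty$. Note that $\sigma^2\leq4$.

{\it Case 1: $\xi(z)=1/2$.} Take $z_0=z$, any $\delta>G(z)$, and $s=\Lambda\delta$. It suffices to prove that $\sigma^2\leq Cs$, and for this we may suppose that $s\leq1/8$.

If $x\in\Omega_s^+$ and $y\in\Omega_s^-$, then $x^1-y^1>2-8s$. It follows that
$$1-\xi(x,y)\leq4s,\qquad|x'-y'|^2\leq4-(2-8s)^2\leq36\,s.$$
Both caps are nonempty by Lemma \ref{caps}. Translate the coordinate $x'$ so that it vanishes at some point of $\Omega_s^-$. Then $|x'|\leq6\sqrt s$ on $\Omega_s^+$ and $|y'|\leq12\sqrt s$ on $\Omega_s^-$. The midpoint $m$ of $x$ and $y$ therefore lies in
$$R=\big\{m\in\Omega:|m^1|\leq2s,\ |m'|\leq9\sqrt s\,\big\}.$$
Moreover, \eqref{threepoint} and \eqref{sizes} give $\phi_0(x)\phi_0(y)\leq Cs^2\phi_0(m)^2$.

The Pr\'ekopa--Leindler inequality \cite{Prekopa} states that nonnegative measurable functions with $h(\frac{x+y}2)^2\geq h_+(x)h_-(y)$ for all $x,y$ satisfy $(\int h)^2\geq\int h_+\int h_-$. We apply it to $h_\pm=\phi_0^2{\bf1}_{\Omega_s^\pm}$ and $h=Cs^2\phi_0^2{\bf1}_R$. By Lemma \ref{caps},
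\begin{equation}\label{middle}
\mu(R)\geq c\,s^{-2}\big[\mu(\Omega_s^+)\mu(\Omega_s^-)\big]^{1/2}\geq c\,s.
\end{equation}
Lemma \ref{caps} may also be used with $1/8$ in place of $s$, which gives
\begin{equation}\label{spread}
\mu(x^1\geq1/2)\geq c,\qquad\mu(x^1\leq-1/2)\geq c.
\end{equation}

Let $\nu$ be the probability measure proportional to $e^{-C_0|x|^2}\mu$. By \eqref{semi}, it has a log-concave density. Since $|x|^2\leq5$ on $\Omega$, we have $c\mu\leq\nu\leq C\mu$. Thus \eqref{middle} and \eqref{spread} hold for $\nu$, with other constants. Lemma \ref{section} provides a line $\ell$ for which
$$\sigma^2\leq\int\dist(x,\ell)^2\,\d\mu\leq C\int\dist(x,\ell)^2\,\d\nu\leq Cs.$$
We have proved that $G\geq c_3\sigma^2$ on $\{\xi=1/2\}$. We may assume $c_3\leq1/4$, so that $c_3\sigma^2\leq1$.

{\it Case 2: $\xi(z)\neq1/2$.} Let $p=\P_z(\tau_{1/2}<\tau)$. By the strong Markov property and Case 1, $G(z)\geq c_3\sigma^2p$. If $\xi(z)>1/2$, then $p=1$, because $\tau<\infty$ almost surely. If $\xi(z)<1/2$, optional stopping gives
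$$S(1/2)\,p=S(\xi(z))-\E_z\int_0^{\tau_{1/2}\wedge\tau}Q_tS'(\xi_t)\,\d t\geq c\,\xi(z)-CG(z),$$
since $Q\leq2W$ on $\{\xi\leq1/2\}$. Therefore $G(z)\geq c\,\sigma^2\xi(z)-CG(z)$, which finishes the proof.
\end{proof}

\subsection{Proof of the quantitative comparison theorem}\label{conclusion}

We now drop the smoothness assumptions. For a locally Lipschitz $V$, condition \eqref{convex} is understood at pairs of points of differentiability. When $V$ is also bounded below, $L$ is defined by closing the form $\int_\Omega(|\nabla f|^2+Vf^2)\,\d x$ on $C_c^\infty(\Omega)$.

\begin{theorem}[Quantitative spectral gap comparison]\label{main}
Let $D>0$ and let $\tilde V\in C^1([-D/2,D/2])$ be even. There is a constant $c>0$, depending only on the function $r\mapsto D^2\tilde V(Dr/2)$ on $[-1,1]$, with the following property. Let $n\geq2$, let $\Omega\subset\R^n$ be a nonempty open convex set with $\diam\Omega\leq D$, and let $V:\Omega\to\R$ be locally Lipschitz and bounded below, with modulus of convexity $\tilde V$. Then
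$$\lambda_1-\lambda_0\geq\tilde\lambda_1-\tilde\lambda_0+c\,\frac{\sigma^2}{D^4},$$
where $\sigma^2>0$ is defined by \eqref{sigma}.
\end{theorem}

\begin{proof}
By scaling we may take $D=2$. By Lemma \ref{approximation} we may assume that $\Omega$ and $V$ are as in Subsection \ref{upper}. If $\eps>\eps_0$, then $\eps\geq\eps_0\sigma^2/4$. If $\eps\leq\eps_0$, then Propositions \ref{prop-upper} and \ref{prop-lower} give $c\,\sigma^2\leq C\max\{\eps,0\}$. Finally, $\sigma>0$, because $\mu$ is absolutely continuous and $n\geq2$. Hence $\eps\geq c\,\sigma^2$ in both cases.
\end{proof}

\section{The optimal remainder in the fundamental gap inequality}

In this section the potential is convex. It is then automatically locally Lipschitz and bounded below on $\Omega$, and $\tilde V=0$ is a modulus of convexity. We denote by $c_\ast$ the universal constant which Theorem \ref{main} provides for $\tilde V=0$.

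\begin{theorem}[Convex potentials]\label{thm-convex}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded open convex set of diameter $D$, and let $V:\Omega\to\R$ be convex. Then
$$\lambda_1-\lambda_0-\frac{3\pi^2}{D^2}\geq c_\ast\frac{\sigma^2}{D^4}\geq\frac{c_\ast}4\cdot\frac{(n-1)^2}{D^4(\lambda_0-\inf_\Omega V)}.$$
\end{theorem}

\begin{proof}
The first inequality is Theorem \ref{main}. For the second, take a minimizing line in \eqref{sigma} as the first coordinate axis. Since $\phi_0\in H_0^1(\Omega)$, the usual proof of the uncertainty principle gives
$$n-1=-2\int_\Omega\phi_0\<x',\nabla_{x'}\phi_0\>\,\d x\leq2\sigma\|\nabla\phi_0\|_{L^2}.$$
It remains to note that $\|\nabla\phi_0\|_{L^2}^2\leq\lambda_0-\inf V$.
\end{proof}

Without a potential the remainder can be expressed geometrically. Recall that the width is the least distance between two parallel hyperplanes enclosing $\Omega$.

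\begin{corollary}\label{cor-width}
If $V=0$ and $\Omega$ has inradius $r$ and width $w$, then
$$\lambda_1-\lambda_0-\frac{3\pi^2}{D^2}\geq\frac{c_\ast}{24}\,\frac{r^2}{D^4}\geq\frac{c_\ast}{96(n+1)}\,\frac{w^2}{D^4}.$$
\end{corollary}

\begin{proof}
Put the origin at the center of an inscribed ball of radius $r$. The test function $(r^2-|x|^2)_+$ shows that $\lambda_0\leq n(n+4)/(2r^2)$. Since $(n-1)^2\geq n(n+4)/12$ for $n\geq2$, the first inequality follows from Theorem \ref{thm-convex}. The second follows from Steinhagen's inequality \cite{Steinhagen}, which gives $w\leq2\sqrt{n+1}\,r$.
\end{proof}

As $w\leq D$, this corollary contains \eqref{ABF}. The following example shows that the orders are the right ones.

\begin{example}{\rm
Let $V=0$ and $\Omega=(0,1)\times\prod_{j=2}^n(0,a_j)$, where $\eta:=\sum_ja_j^2\leq1$. Separation of variables gives
$$\lambda_1-\lambda_0=3\pi^2,\qquad D^2=1+\eta,\qquad\sigma^2=\Big(\frac1{12}-\frac1{2\pi^2}\Big)\eta.$$
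Hence
$$\lambda_1-\lambda_0-\frac{3\pi^2}{D^2}=3\pi^2(1+\eta)\frac\eta{D^4}.$$
The first inequality of Theorem \ref{thm-convex} can thus be reversed, up to a universal factor, for all these boxes in all dimensions.

If all $a_j$ are equal to $a$, then $\lambda_0=\pi^2(1+(n-1)a^{-2})$, so that $(n-1)^2/\lambda_0\geq\eta/(2\pi^2)$. Therefore \eqref{result2} is also optimal up to a universal factor. In this case $w=2r=a$. Letting $a\to0$, we see that the exponent $2$ in Corollary \ref{cor-width} cannot be decreased in any dimension.}
\end{example}

\begin{remark}{\rm
We have not determined the best value of $c_\ast$. Nor do we claim that the dependence on $n$ in Corollary \ref{cor-width} is optimal.}
\end{remark}

\appendix

\section{Some technical results}

The first lemma bounds a hitting probability by an energy. Its proof combines two known devices: Wang's dimension-free Harnack inequality \cite{Wang}, obtained by the coupling of \cite{ATW}, and the martingale decomposition of Lyons and Zheng \cite{LZ}. We include the argument to make clear that the constant does not depend on $n$.

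\begin{lemma}\label{capacity}
In the setting of Subsection \ref{upper}, let $X$ be the diffusion with generator $A$, and let $0<t_0<t_1$. There is $C=C(C_0,t_0,t_1)$ such that for all $x\in\Omega$ and $g\in C^\infty(\bar\Omega)$,
$$\P_x\Big(\sup_{t_0\leq t\leq t_1}g(X_t)\geq1\Big)\leq C\int_\Omega(g^2+|\nabla g|^2)\,\d\mu.$$
\end{lemma}

\begin{proof}
Let $P_t$ be the semigroup of $X$. Set $h=t_0/2$ and $k=4C_0+2/h$. Let $X$ solve the first equation in \eqref{SDE} with $X_0=x$. Given $y\in\Omega$, let $\bar X_0=y$ and
$$\d\bar X_t=\sqrt2\,\d B_t+2\nabla u(\bar X_t)\,\d t+k\frac{X_t-\bar X_t}{|X_t-\bar X_t|}\,\d t$$
until the two processes meet, and put $\bar X=X$ afterwards. The additional drift is bounded by $k$. By Girsanov's theorem, there is an equivalent probability measure on $\F_h$ under which $\bar X$ is the $A$-diffusion started at $y$, and whose density has second moment at most $e^{k^2h/2}$. In particular, $\bar X$ does not reach $\partial\Omega$. By \eqref{semi}, before the meeting time,
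$$\frac{\d}{\d t}|X_t-\bar X_t|\leq2C_0|X_t-\bar X_t|-k\leq-\frac2h.$$
Thus $\bar X_h=X_h$, and the Cauchy--Schwarz inequality gives
$$(P_hf(y))^2\leq e^{k^2h/2}P_h(f^2)(x)$$
for every bounded Borel function $f$. Integrating in $x$ with respect to $\mu$, we get $\sup|P_hf|\leq C\|f\|_{L^2(\mu)}$. By symmetry and duality, $\|P_hf\|_{L^2(\mu)}\leq C\|f\|_{L^1(\mu)}$. Hence the law of $X_{t_0}$ is at most $C\mu$, whatever the starting point.

By the Markov property, it remains to estimate $\E_\mu\sup_{t\leq t_1}g(X_t)^2$. Let
$$N_t=g(X_t)-g(X_0)-\int_0^tAg(X_r)\,\d r,$$
and let $\hat N$ be defined in the same way from the reversed path $(X_{t_1-t})_{t\leq t_1}$. Under $\P_\mu$ the process is reversible. So $N$ and $\hat N$ are martingales in the forward and backward filtrations respectively, and their second moments at time $t_1$ equal $2t_1\int|\nabla g|^2\,\d\mu$. Since
$$g(X_t)=g(X_0)+\tfrac12N_t-\tfrac12\big(\hat N_{t_1}-\hat N_{t_1-t}\big),$$
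Doob's inequality completes the proof.
\end{proof}

For the next lemma we recall three facts about a log-concave probability density $p$ on $\R^k$.
\begin{itemize}
\item[(a)] The marginals of $p$ are log-concave \cite{Prekopa}.
\item[(b)] If $\Sigma$ is the covariance matrix of $p$, then $\sup p\leq C_k(\det\Sigma)^{-1/2}$, where $C_k$ depends only on $k$ \cite[Section 5]{LV}. We need this only for $k=1,2$.
\item[(c)] If $\int_{|x|\leq r}p\geq\theta$, then $\int_{|x|>\lambda r}p\leq(1-\theta)^{(\lambda+1)/2}$ for all $\lambda\geq1$ \cite{LS}.
\end{itemize}

\begin{lemma}\label{section}
Let $\nu$ be a probability measure on $\R^n$ with a log-concave density $p$ of bounded support. Suppose that, for some $\theta,\eta,r>0$,
$$\nu(x^1\geq1/2)\geq\theta,\qquad\nu(x^1\leq-1/2)\geq\theta,\qquad\nu(|x^1|\leq\eta,\ |x'|\leq r)\geq\theta\eta.$$
Then there is a line $\ell$ with $\int\dist(x,\ell)^2\,\d\nu\leq C_\theta r^2$, where $C_\theta$ depends only on $\theta$.
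\end{lemma}

\begin{proof}
The variance $a^2$ of $x^1$ is at least $\theta/4$. By (a) and (b), the density $p_1$ of $x^1$ is at most $C_\theta$. The last hypothesis provides $t\in[-\eta,\eta]$ such that $\int_{|x'|\leq r}p(t,x')\,\d x'\geq\theta/2$. In particular, $p_1(t)\geq\theta/2$. The probability measure $\nu_t$ on $\R^{n-1}$ with density $p(t,\cdot)/p_1(t)$ is log-concave, and it gives mass at least $\theta/(2C_\theta)$ to $\{|x'|\leq r\}$. By (c),
\begin{equation}\label{moment}
\int|x'|^2\,\d\nu_t\leq C_\theta r^2.
\end{equation}

For $2\leq j\leq n$, let $l_j$ be the affine function on $\R$ which minimizes $\int(x^j-l_j(x^1))^2\,\d\nu$, and let $b_j^2$ be the minimum. The covariance matrix of $(x^1,x^j)$ has determinant $a^2b_j^2$. By (a) and (b), the joint density $p_{1j}$ of these two coordinates is at most $C_\theta/b_j$. Under $\nu_t$, the coordinate $x^j$ therefore has density $p_{1j}(t,\cdot)/p_1(t)\leq C_\theta/b_j$. A probability density on $\R$ which is bounded by $h$ has second moment at least $1/(12h^2)$. Hence $b_j^2\leq C_\theta\int(x^j)^2\,\d\nu_t$.

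Summing over $j$ and using \eqref{moment}, we obtain $\sum_jb_j^2\leq C_\theta r^2$. The line $\ell=\{x:x^j=l_j(x^1),\ 2\leq j\leq n\}$ has the required property.
\end{proof}

Finally, we justify the reduction to smooth data.

\begin{lemma}[Approximation lemma]\label{approximation}
Let $\Omega$ and $V$ be as in Theorem \ref{main}. There are smooth strictly convex domains $\Omega_k\subset\Omega$ and potentials $V_k\in C^\infty(\bar\Omega_k)$ with modulus of convexity $\tilde V$, for which $\lambda_0$, $\lambda_1$ and $\sigma^2$ converge to the corresponding quantities of $(\Omega,V)$.
\end{lemma}

\begin{proof}
Exhaust $\Omega$ by an increasing sequence of smooth uniformly convex domains with $\bar\Omega_k\subset\Omega$. Let $V_k$ be a mollification of $V$ with $|V_k-V|\leq1/k$ on $\Omega_k$. Condition \eqref{convex} is preserved by translations and averages, so it holds for $V_k$.

Let $\mathcal E$ be the quadratic form of $L$. The spaces $H_0^1(\Omega_k)$ increase, they lie in the domain of $\mathcal E$, and their union contains $C_c^\infty(\Omega)$. By the min--max principle, the eigenvalues converge. The ground states $\phi_{0,k}$, extended by zero, satisfy
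$$(\lambda_1-\lambda_0)\big(1-\<\phi_{0,k},\phi_0\>_{L^2}^2\big)\leq\mathcal E(\phi_{0,k})-\lambda_0\longrightarrow0.$$
Thus $\phi_{0,k}\to\phi_0$ in $L^2(\Omega)$. As $\Omega$ is bounded, the covariance matrices of the ground state measures converge, and so do the sums of their $n-1$ smallest eigenvalues.
\end{proof}

\end{document}
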